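\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\title{Delta invariants of Fano spectral covers of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

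\begin{document}

\begin{abstract}
We prove that every smooth Fano hypersurface of degree $qa$ in $\bP(1^{n+1},a)$ with $a,q\geq 2$ is K-stable, by giving a lower bound for delta invariants of weighted hypersurfaces of arbitrary index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

A standard way to produce K\"ahler--Einstein Fano manifolds is to take finite covers of a known one. When the cover is Galois, the problem descends to a pair on the base, and this has been used with much success \cite{AGP06,Der16,LZ22}. For covers without symmetry there is no such descent. The simplest of these are the \emph{spectral covers} of $\bP^n$, namely the hypersurfaces
\begin{equation}\label{eq:cover}
X=\{y^q+g_1(x)y^{q-1}+\dots+g_q(x)=0\}\subset\bP(1^{n+1},a),\qquad \deg g_i=ia.
\end{equation}
For $q\geq3$ a general one is not Galois. It is natural to ask whether all smooth Fano manifolds of this form are K-polystable. This is the first case of the same question for smooth weighted hypersurfaces, which is studied in \cite{ST21,ST24,CFST26}.

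The known results need either a general equation or a small Fano index. The general member of each family \eqref{eq:cover} is K-polystable by \cite{CDG26}, see also \cite{ST21}. Sano and Tasin \cite{ST24} treat the smooth weighted hypersurfaces of index one and two, using the method of Abban and Zhuang \cite{AZ22}. For $a=1$ the question is \cite[Problem 6]{XZ26}; we refer to \cite{Fuj19b,AZ22,AZ23,LX26} for progress on it. In this paper we answer the question for every $a\geq2$, with no condition on the equation, the degree or the index.

\subsection{Main results}
We work over $\bC$. Recall that a Fano variety $X$ is K-semistable if and only if $\delta(X)\geq1$, and that it is K-stable if $\delta(X)>1$ \cite{FO18,BJ20}.

\begin{theorem}\label{thm:cover}
Let $a,q\geq2$ and let $X$ be a smooth hypersurface \eqref{eq:cover} of degree $d=qa$. Assume that $X$ is Fano, that is, $I:=n+1+a-d>0$. Then
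$$
\delta(X)\geq1+\frac{(d-a)(a-1)}{I(n+a)}.
$$
In particular, $X$ is K-stable and admits a K\"ahler--Einstein metric.
\end{theorem}

For fixed $a$ and $d$ the gap above $1$ has order $n^{-2}$, and Example \ref{ex:sharp} shows that this order is optimal. Since smooth triple covers of high dimensional projective spaces are spectral, we get the following consequence.

\begin{corollary}\label{cor:triple}
Every Fano manifold of dimension $n\geq4$ with a finite morphism of degree three to $\bP^n$ is K-stable.
\end{corollary}

Theorem \ref{thm:cover} is a special case of an estimate which allows more weights and quotient singularities.

\begin{theorem}\label{thm:main}
Let $X\subset\bP(a_0,\dots,a_n,a)$ be a quasi-smooth well-formed hypersurface of degree $d$, where $n\geq2$ and $a_0\leq\dots\leq a_n\leq a$. Assume that $d=qa$ for an integer $q\geq2$ and that $I:=a_0+\dots+a_n+a-d>0$. Put
$$
j_0:=\min_{0\leq i\leq n}a_i\Big\lfloor\frac{a-a_0}{a_i}\Big\rfloor.
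$$
Then
$$
\delta(X)\geq\frac{(n+1)a_0(I+j_0)}{I(I+j_0+d-a)}.
$$
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} does not settle the question for all smooth weighted hypersurfaces. If several weights exceed $1$, it gives K-stability only in a range of indices, see Example \ref{ex:two}. If all weights equal $1$, it gives K-semistability but not K-stability.
\end{remark}

Let us describe the proof. Let $f$ be the equation of $X$ and let $E$ be a prime divisor over $X$. We consider the arcs in the ambient affine space along which every polynomial of low degree vanishes at least as much as it does along $E$. These arcs need not lie on $\{f=0\}$. Let $t$ be the least order of $f$ along them. We prove two inequalities,
\begin{equation}\label{eq:two}
(n+1)a_0S\leq A+\Big(1-\frac1q\Big)t\qquad\text{and}\qquad(I+j_0)t\leq dA,
\end{equation}
where $A$ is the log discrepancy of $E$ and $S$ is its expected vanishing order on $\mO_X(1)$. Eliminating $t$ gives the theorem.

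The first inequality uses leading terms as in \cite{dFEM04}, a form of the Chebyshev transform of \cite{WN14}, and the Cartier operator in place of an extension theorem, as in the theory of Frobenius splitting \cite{BK05}. The second uses the restriction theorem for Hodge ideals \cite{MP19} and the classical relation between $b$-functions and oscillatory integrals \cite{Mal74}. Minimal exponents, which are closely related to Hodge ideals, were applied to the GIT stability of hypersurfaces by Park \cite{Par25}.

Section \ref{sec:pre} fixes the notation and states the results that we quote. The two inequalities in \eqref{eq:two} are proved in Sections \ref{sec:S} and \ref{sec:A}, and the main results are deduced at the end of Section \ref{sec:A}. Section \ref{sec:ex} contains examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Weighted hypersurfaces and delta invariant}
From now on $X$ is as in Theorem \ref{thm:main}. The coordinates are $z=(x_0,\dots,x_n,y)$, with $\deg x_i=a_i$ and $\deg y=a$. Quasi-smoothness at the point $(0,\dots,0,1)$ forces $f$ to contain $y^q$ or a monomial $y^kx_i$. In the second case $a$ divides $a_i$, so $a_i=a$. Thus, after a linear change of the variables of weight $a$, we may assume that $f$ is monic of degree $q$ in $y$. We put
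$$
m:=n+1,\qquad\Sigma:=a_0+\dots+a_n=I+d-a,\qquad e:=d-a+a_0-1.
$$
Note that $a\leq e<d$.

Let $R=\bC[x,y]/(f)=\bigoplus_rR_r$, and write $R_{\leq r}=\bigoplus_{k\leq r}R_k$. As $e<d$, we can regard the elements of $R_{\leq e}$ as polynomials; their degree in $y$ is at most $q-1$. Let $Y=\operatorname{Spec}R$. Then $Y^*=Y\setminus\{0\}$ is smooth of dimension $m$, and its regular $m$-forms are the elements of $R\cdot\Omega$, where
$$
\Omega=\frac{dx_0\wedge\dots\wedge dx_n}{f_y}
$$
is homogeneous of degree $I$.

Since $X$ is well-formed, $-K_X=\mO_X(I)$, and a prime divisor over $X$ corresponds to a $\bC^*$-invariant prime divisor $E$ on a smooth equivariant birational model of $Y^*$. The vanishing orders and the log discrepancy are multiplied by the same factor under this correspondence. We fix such an $E$ and write
$$
v:=\ord_E,\qquad A:=1+\ord_E(\Omega).
$$
The valuation $v$ is nonnegative on $R$, and its valuation ideals are homogeneous. A basis of $R_r$ is \emph{compatible with $v$} if every subspace $\{v\geq\lambda\}$ is spanned by a part of it. Let $w_r$ be the sum of the values of $v$ on such a basis, and let
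$$
S:=\lim_{r\to\infty}\frac{w_r}{r\dim R_r}.
$$
By \cite{BJ20} we have
\begin{equation}\label{eq:delta}
\delta(X)=\inf_E\frac{A}{I\cdot S}.
\end{equation}

\subsection{The hull of a divisor}
Let $\bK$ be the algebraic closure of $\bC(\tau)$ in the field of Puiseux series, with its valuation $\val$ normalized by $\val\tau=1$. We extend $v$ to $R\otimes\bK$ by
$$
\nu\Big(\sum_b\gamma_bs_b\Big):=\min_b\big(\val\gamma_b+v(s_b)\big),
$$
where $\{s_b\}$ is a homogeneous basis of $R$ compatible with $v$. Then $\nu(ss')\geq\nu(s)+\nu(s')$.

On $R_{\leq r}\otimes\bK$ the function $\nu$ is a diagonalizable norm, written additively. Its subspaces, quotients and exterior powers inherit diagonalizable norms, still denoted by $\nu$, and the norms on determinants are compatible with exact sequences \cite[\S\S1--2]{BE21}. We will use Hadamard's inequality in the following form. Let $s_1,\dots,s_h$ be a basis of a diagonalizable normed space, and let $c_1,\dots,c_h$ be linear forms with $\val c_i(s)\geq\nu(s)-\psi_i$ for all $s$. Then
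\begin{equation}\label{eq:hadamard}
\nu(s_1\wedge\dots\wedge s_h)\leq\val\det\big(c_i(s_l)\big)+\sum_i\psi_i.
\end{equation}
Indeed, the claim does not depend on the basis, and it is clear for an orthogonal one.

\begin{definition}
Let $G_1,\dots,G_N$ be a homogeneous basis of $R_1\oplus\dots\oplus R_e$ compatible with $v$. Put $e_k=\deg G_k$ and $\lambda_k=v(G_k)$. The \emph{hull} of $E$ is
$$
\mH:=\{Q\in\bK^{n+2}\mid\val G_k(Q)\geq\lambda_k\text{ for all }k\}.
$$
\end{definition}

The hull is open in the valuation topology, and
\begin{equation}\label{eq:hull}
\val G(Q)\geq\nu(G)\qquad\text{for all }Q\in\mH,\ G\in R_{\leq e}\otimes\bK.
\end{equation}
In particular the coordinates of a point of $\mH$ have nonnegative valuation.

\subsection{Hodge ideals and the $V$-filtration}
Let $\Phi$ be a reduced polynomial on an affine space, let $\gamma\in(0,1]$ be rational and let $k\in\bN$. We write $I_k(\Phi^\gamma)$ for the $k$-th Hodge ideal of the divisor $\gamma\cdot\operatorname{div}(\Phi)$. Let $V^\bullet$ be the Kashiwara--Malgrange filtration on the graph module $\bigoplus_i\mO\,\partial_t^i\delta_\Phi$, indexed so that $\partial_tt-\gamma$ is nilpotent on $\operatorname{Gr}_V^\gamma$. We need the following facts.

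\begin{theorem}\label{thm:hodge}
With this notation:
\begin{enumerate}
\item {\rm(\cite{MP19})} Hodge ideals commute with smooth pullback. If $H$ is a smooth hypersurface and $\Phi|_H$ is reduced, then $I_k((\Phi|_H)^\gamma)\subset I_k(\Phi^\gamma)\cdot\mO_H$.
\item {\rm(\cite{MP20})} The ideal $I_k(\Phi^\gamma)$ consists of the sums
$$
\sum_{i=0}^k\gamma(\gamma+1)\cdots(\gamma+i-1)\,\Phi^{k-i}v_i\qquad\text{with}\qquad\sum_{i=0}^kv_i\partial_t^i\delta_\Phi\in V^\gamma.
$$
\item {\rm(\cite{Zha21})} Suppose that $\Phi$ is weighted homogeneous of degree $d$ with an isolated singularity, and let $W$ be the sum of the weights. Then $I_k(\Phi^\gamma)$ contains every homogeneous polynomial $g$ with $\deg g+W\geq(k+\gamma)d$.
\item {\rm(\cite{Sab87})} If $\xi\in V^\gamma$, then there is a nonzero polynomial $b$, whose roots are real and at most $-\gamma$, such that $b(s)\xi\in\sum_{i\geq1}\mathcal D[s]\,t^i\xi$, where $s=-\partial_tt$.
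\end{enumerate}
\end{theorem}

\section{Upper bound for expected vanishing orders}\label{sec:S}

In this section we prove the first inequality in \eqref{eq:two}.

\begin{proposition}\label{prop:S}
For every $Q\in\mH$ we have
$$
ma_0S\leq A+\Big(1-\frac1q\Big)\val f(Q).
$$
\end{proposition}

We may assume that $f(Q)\neq0$. Write $Q=(x',y')$. A small perturbation keeps $Q$ in $\mH$ and does not change $\val f(Q)$, so we may also assume that the roots $y_1,\dots,y_q\in\bK$ of $f(x',y)$ are distinct. They have nonnegative valuation, because $f$ is monic. The functions $\xi_i=x_i-x_i'$ are local coordinates on $Y_\bK$ at each point $P_l=(x',y_l)$, and $\nu(\xi_i)\geq0$.

Order $\bN^m$ lexicographically, and put $\Delta_r=\{\alpha\in\bN^m\mid\sum a_i\alpha_i\leq r\}$. The space $R_{\leq r}\otimes\bK$ has the basis
\begin{equation}\label{eq:basis}
\xi^\alpha y^l,\qquad0\leq l<q,\quad\alpha\in\Delta_{r-la}.
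\end{equation}
For $\alpha\in\Delta_r$, let $F_r^\alpha$ be the span of the elements $\xi^\beta y^l$ of this basis with $\beta\geq\alpha$. It is the intersection of $R_{\leq r}\otimes\bK$ with the ideal $(\xi^\beta\mid\beta\geq\alpha)$, so $F_r^\alpha F_{r'}^{\alpha'}\subset F_{r+r'}^{\alpha+\alpha'}$. The Taylor series of $s\in F_r^\alpha$ at $P_i$ contains only monomials $\xi^\beta$ with $\beta\geq\alpha$. Let $c_i(s)$ be the coefficient of $\xi^\alpha$ in it, and put
$$
\psi_i(r,\alpha):=\sup\{\nu(s)-\val c_i(s)\mid s\in F_r^\alpha,\ c_i(s)\neq0\}.
$$
This number is finite. It is nonnegative, as we see by taking $s=\xi^\alpha$. Since $c_i$ is multiplicative, $\psi_i$ is superadditive in $(r,\alpha)$. Finally, write $\one=(1,\dots,1)$ and put
$$
\varphi_i:=\sup\Big\{\frac{\psi_i(D,k\one)}{k}\ \Big|\ k\geq1,\ k\Sigma\leq D<k(\Sigma+a_0)\Big\}.
$$
We first bound the average of the $\varphi_i$ from below.

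\begin{lemma}\label{lem:average}
We have $ma_0S\leq\frac1q\sum_{i=1}^q\varphi_i$.
\end{lemma}

\begin{proof}
Let $M_r=\#\Delta_r$. The basis \eqref{eq:basis} is obtained from the $\bC$-basis $x^\alpha y^l$ of $R_{\leq r}$ by a unitriangular matrix. Hence the value of $\nu$ on its wedge product is
$$
\sum_{k\leq r}w_k=\Big(\frac{m}{m+1}S+o(1)\Big)\,q\,rM_r.
$$
We compute the same number with the filtration $F_r^\bullet$. The graded piece of index $\alpha$ has the basis $\xi^\alpha,\xi^\alpha y,\dots,\xi^\alpha y^{h-1}$ for some $h\leq q$. The forms $c_1,\dots,c_h$ descend to it, and their matrix is the Vandermonde matrix of $y_1,\dots,y_h$. By \eqref{eq:hadamard} and $\psi_i\geq0$,
\begin{equation}\label{eq:det}
\Big(\frac{m}{m+1}S+o(1)\Big)\,q\,rM_r\leq\sum_{i=1}^q\sum_{\alpha\in\Delta_r}\psi_i(r,\alpha)+O(M_r).
\end{equation}

Let $\sigma=\sum_{\alpha\in\Delta_r}\alpha$. The formula for the barycenter of a simplex gives
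$$
\sigma_l=(1+o(1))\frac{rM_r}{(m+1)a_l},\qquad0\leq l\leq n.
$$
Fix $\epsilon>0$ and put
$$
k=\Big\lceil(1+\epsilon)\frac{rM_r}{(m+1)a_0}\Big\rceil,\qquad D=rM_r+\sum_la_l(k-\sigma_l).
$$
For large $r$ we have $k\geq\sigma_l$ for all $l$, and
$$
0\leq D-k\Sigma=(1+o(1))\frac{rM_r}{m+1}<ka_0.
$$
As $\psi_i$ is superadditive and nonnegative,
$$
\sum_{\alpha\in\Delta_r}\psi_i(r,\alpha)\leq\psi_i(rM_r,\sigma)\leq\psi_i(D,k\one)\leq k\varphi_i.
$$
Insert this in \eqref{eq:det}, and let $r\to\infty$ and then $\epsilon\to0$.
\end{proof}

Next we bound each $\varphi_i$ from above. The idea is to turn a function of large degree into an element of $R_{\leq e}\otimes\bK$, which can then be evaluated at $Q$.

\begin{lemma}\label{lem:cartier}
For every $i$ we have $\varphi_i\leq A+\val f(Q)-\val(y'-y_i)$.
\end{lemma}

\begin{proof}
Fix $k$ and $D$ as in the definition of $\varphi_i$, and fix $s\in F_D^{k\one}$ with $c:=c_i(s)\neq0$. Put $h=f(x',y)/(y-y_i)$. Then
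$$
h\in R_{\leq d-a}\otimes\bK,\qquad\nu(h)\geq0,\qquad h(P_l)=\delta_{il}f_y(P_l).
$$

We reduce these data to positive characteristic. They involve finitely many algebraic Puiseux series, and by Eisenstein's theorem all coefficients of these series lie in a finitely generated subring of $\bC$. We enlarge this ring so that $f$, the model of $Y^*$, the divisor $E$ and a compatible basis of $R_{\leq\max(D,e)}$ containing the $G_l$ are defined over it. At a general closed point the following properties persist:
\begin{itemize}
\item $Y^*$ is smooth, $E$ is geometrically integral, and $\ord_E\Omega=A-1$;
\item the chosen basis is compatible with $v$ and has the same values;
\item the finitely many series under consideration have the same valuations.
\end{itemize}
Such points exist in every large characteristic $p$, and we take $p\equiv1\pmod k$. We keep the same notation, but now work over the algebraic closure $\kappa$ of the residue field, and replace $\bK$ by the perfect closure of the field of Puiseux series over $\kappa$. Inequality \eqref{eq:hull} still holds for $Q$.

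Let $C$ be the Cartier operator on the top forms of $Y^*$, extended $p^{-1}$-linearly to $\bK$. In local coordinates it is given by
\begin{equation}\label{eq:C}
C\Big(\sum_\alpha\gamma_\alpha\xi^\alpha\,d\xi\Big)=\sum_\alpha\gamma_{p\alpha+(p-1)\one}^{1/p}\,\xi^\alpha\,d\xi,
\end{equation}
see \cite[\S1.3]{BK05}. Define $G\in R\otimes\bK$ by
$$
G\,\Omega=C\big(s^{(p-1)/k}\,h\,\Omega\big).
$$
This element has three properties.

First, $C$ sends a homogeneous form of degree $r$ to a form of degree $r/p$, or to zero. Hence all components of $G\Omega$ have degree at most
$$
\frac{p-1}{p}\cdot\frac Dk+\frac{\Sigma}{p}<\Sigma+a_0.
$$
Since $\deg\Omega=I$, this means that $G\in R_{\leq e}\otimes\bK$.

Second, formula \eqref{eq:C} in local coordinates at a general point of $E$ shows that $1+\ord_EC(\omega)\geq(1+\ord_E\omega)/p$ for every top form $\omega$ over $\kappa$. Therefore
\begin{equation}\label{eq:nuG}
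\nu(G)\geq\frac{p-1}{pk}\,\nu(s)-A.
\end{equation}

Third, the coefficient of $\xi^{(p-1)\one}$ in the Taylor series of $s^{(p-1)/k}h/f_y$ at $P_l$ is the product of the coefficients of the least possible monomials in the factors, namely $\delta_{il}c^{(p-1)/k}$. So \eqref{eq:C} gives
$$
G(P_l)/f_y(P_l)=\delta_{il}\,c^{(p-1)/(pk)}.
$$

The polynomial $G(x',y)$ has degree less than $q$, so Lagrange interpolation yields
$$
G(Q)=c^{(p-1)/(pk)}\,\frac{f(Q)}{y'-y_i}.
$$
Together with \eqref{eq:hull} and \eqref{eq:nuG}, this shows that
$$
\frac{p-1}{p}\cdot\frac{\nu(s)-\val c}{k}\leq A+\val f(Q)-\val(y'-y_i).
$$
All valuations here are the same as in characteristic zero. Let $p\to\infty$, and then take the supremum over $k$, $D$ and $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:S}]
We have $\sum_i\val(y'-y_i)=\val f(Q)$. Average the inequalities of Lemma \ref{lem:cartier} over $i$ and apply Lemma \ref{lem:average}.
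\end{proof}

\section{Lower bound for log discrepancies}\label{sec:A}

In this section we prove the second inequality in \eqref{eq:two}. We fix a homogeneous polynomial $g$ of degree $j\leq a-a_0$ with $v(g)=0$, and put
$$
\beta:=1+\frac{I+j}{d}.
$$
Integrals over complex vector spaces are taken with respect to Lebesgue measure.

\begin{proposition}\label{prop:A}
Let $t_1>0$ be a rational number such that $\val f(Q)\geq t_1$ for all $Q\in\mH$. Then $(I+j)t_1\leq dA$.
\end{proposition}

We begin by showing that terms of degree at most $e$ do not slow down the decay of the oscillatory integral with phase $f$ and amplitude $|g|^2$. Put $G_0=1$ and $e_0=0$.

\begin{lemma}\label{lem:decay}
Let $c_0,\dots,c_N\in\tau\,\bC[\tau,u]$, and let
$$
\Phi(z,\ell,\tau,u)=f(z)+\sum_{k=0}^Nc_k(\tau,u)\,\ell_k\,G_k(z).
$$
There is $\epsilon_0>0$ with the following property. Let $\phi$ be a smooth function with compact support in $\{|\tau|,|u|<\epsilon_0\}$, and put $J(P)=\int|g|^2\phi\,e^{i\re(P\Phi)}$ for $P\in\bC$. Then for every $\beta'<\beta$,
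$$
\int_\bC\eta(P/\varrho)\,J(P)\,dP=O(\varrho^{2-2\beta'})\qquad(\varrho\to\infty),
$$
uniformly for $\eta$ in any $C^\infty$-bounded set of radial functions supported in $\{1/2\leq|P|\leq2\}$.
\end{lemma}

\begin{proof}
Write $\beta=k+\gamma$ with $k\in\bN$ and $\gamma\in(0,1]$. Give $\tau$ and $u$ degree $0$, and give $\ell_l$ degree $d-e_l$. Then $\Phi$ is homogeneous of degree $d$. It is reduced, because it is monic in $y$ and its restriction to $\{\tau=0\}$ is $f$. The ideal $I_k(\Phi^\gamma)$ and the filtration $V^\bullet$ are graded.

We have $d-e_l\geq a-a_0+1>j$. So the polynomials of degree $j$ do not involve $\ell$, and they form the finite $\bC[\tau,u]$-module $M=R_j\otimes\bC[\tau,u]$. By Theorem \ref{thm:hodge}(3) we have $R_j\subset I_k(f^\gamma)$. By Theorem \ref{thm:hodge}(1), the submodule $M\cap I_k(\Phi^\gamma)$ maps onto $M/\tau M$. Nakayama's lemma gives $h\in1+\tau\bC[\tau,u]$ with $\tilde g:=hg\in I_k(\Phi^\gamma)$. We choose $\epsilon_0$ so that $h$ has no zero on $\{|\tau|,|u|<\epsilon_0\}$. After dividing $\phi$ by $|h|^2$, we may replace $g$ by $\tilde g$.

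Apply Theorem \ref{thm:hodge}(2) to $\tilde g$ and take homogeneous parts. For $i<k$ the coefficient $v_i$ has degree $j-(k-i)d<0$, so it vanishes. Thus $\tilde g\,\partial_t^k\delta_\Phi\in V^\gamma$. Write $[s]_k=s(s-1)\cdots(s-k+1)$. Under the usual identification of $\delta_\Phi$ with $\Phi^s$, the element $\partial_t^k\delta_\Phi$ becomes $(-1)^k[s]_k\Phi^{s-k}$, and $t$ acts by $s\mapsto s+1$. So Theorem \ref{thm:hodge}(4) gives an identity
\begin{equation}\label{eq:bfunction}
b(s)\,[s]_k\,\tilde g\,\Phi^{s-k}=\sum_{i\geq1}L_i(s)\big([s+i]_k\,\tilde g\,\Phi^{s+i-k}\big),
\end{equation}
with finitely many $L_i\in\mathcal D[s]$, where the roots of $b$ are at most $-\gamma$.

For $l\in\bN$ put
$$
Z_\phi(s,l)=[s+l]_k\int|\tilde g|^2\,\Phi^l\,|\Phi|^{2(s-k)}\phi.
$$
For large $l$ this function is holomorphic on $\re s>-\gamma$, with polynomial growth on vertical strips. For $\re s\gg0$, identity \eqref{eq:bfunction} and integration by parts give
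$$
b(s+l)\,Z_\phi(s,l)=\sum_{i\geq1}Z_{L_i(s+l)^*\phi}(s,l+i).
$$
By descending induction on $l$, the function $Z_\phi(s,0)$ extends to $\re s>-\gamma$ with the same properties. In other words,
$$
Z(w)=\int|\tilde g|^2|\Phi|^{-2w}\phi
$$
extends to $\re w<\beta$, with at most simple poles at $1,\dots,k$ and polynomial growth on vertical strips.

Let $\Theta(\zeta)=\int\eta(P)e^{i\re(P\zeta)}dP$, a radial Schwartz function. Its Mellin transform $\Theta^*(w)=\int_0^\infty\Theta(r)r^{2w-1}dr$ is holomorphic on $\re w>0$ and decreases rapidly on vertical strips, uniformly in $\eta$. It vanishes at every positive integer, since its value there is a multiple of a derivative of $\eta$ at $0$. For small $w_0>0$, Mellin inversion gives
$$
\int\eta(P/\varrho)J(P)\,dP=\varrho^2\int|\tilde g|^2\phi\,\Theta(\varrho\Phi)=\frac{\varrho^2}{\pi i}\int_{\re w=w_0}\Theta^*(w)Z(w)\varrho^{-2w}dw.
$$
The integrand is holomorphic on $0<\re w<\beta$. We may assume $\beta'>0$, and we conclude by moving the contour to $\re w=\beta'$.
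\end{proof}

We now choose the perturbation. Fix rational numbers $t$ and $s$ with
$$
0<t<t_1,\qquad0<s<\beta-1,
$$
and a positive integer $L$ with $Lt\in\bZ$. Since $e_k<d$, for a large integer $B$ the integers
$$
T:=Lt+Bd,\qquad\mu_k:=T-L\lambda_k-Be_k\quad(1\leq k\leq N)
$$
are all positive. Define
$$
\mathbf b(z,\tau)=\big(\tau^T,\ \tau^{\mu_1}G_1(z),\dots,\tau^{\mu_N}G_N(z)\big).
$$
Let $\Xi_0\geq0$ be the Fourier transform of a function in $C_c^\infty(\bC^{N+1})$, with $\Xi_0(0)>0$. For a large integer $M$, to be chosen below, put $\Xi(w)=|w_0|^{2M}\Xi_0(w)$. Then
\begin{equation}\label{eq:Xi}
\Xi(w)=\int\theta(\ell)\,e^{i\re(\ell\cdot w)}d\ell
\end{equation}
for some $\theta\in C_c^\infty(\bC^{N+1})$. Let $\phi_0(z,\tau)\geq0$ be a smooth function which equals $1$ near the origin and has sufficiently small support. Put
$$
d\mu=|g|^2\phi_0\,dz\,d\tau,\qquad W(r)=\int\Xi(r\mathbf b)\,d\mu\quad(r\in\bC).
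$$
The next lemma is the only place where the hypothesis on $t_1$ is used.

\begin{lemma}\label{lem:volume}
If $M$ is large, then $\int_\bC|r|^{2s}W(r)\,dr<\infty$.
\end{lemma}

\begin{proof}
Any nonzero $Q\in\bK^{n+2}$ can be moved into $\mH$ by the weighted action of a rational power of $\tau$. The hypothesis therefore gives
$$
\val f(Q)\geq t_1+\min_{1\leq k\leq N}\frac{d}{e_k}\big(\val G_k(Q)-\lambda_k\big).
$$
This applies to every germ of an algebraic curve at the origin of the $(z,\tau)$-space which is not contained in $\{\tau=0\}$. We clear denominators, use the valuative criterion for integral dependence, and substitute $\tau^L$ for $\tau$. The result is that, near the origin,
\begin{equation}\label{eq:loj}
|f(z)|\leq C\,|\tau|^{Lt_1}\max_{1\leq k\leq N}\big|\tau^{-L\lambda_k}G_k(z)\big|^{d/e_k}.
\end{equation}

For $\epsilon>0$ let $U_r$ be the set where $|r\mathbf b|\leq|r|^\epsilon$ and $|r\tau^T|\geq|r|^{-\epsilon}$. On $U_r$ we have
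$$
|G_k|\leq|r|^{2\epsilon}|\tau|^{L\lambda_k+Be_k},\qquad|\tau|\leq|r|^{-(1-\epsilon)/T},
$$
and so \eqref{eq:loj} gives
$$
|rf|\leq C\,|r|^{(2d+1)\epsilon}\,|\tau|^{L(t_1-t)}.
$$
Fix $\epsilon$ so small that the right side tends to $0$ uniformly as $r\to\infty$, and then take $M\geq\beta/\epsilon$. Outside $U_r$ we have $\Xi(r\mathbf b)=O(|r|^{-2\beta})$. Since $\Xi\geq0$, it follows that for large $|r|$,
$$
W(r)\leq2\re\int\Xi(r\mathbf b)\,e^{i\re(rf)}d\mu+O(|r|^{-2\beta}).
$$
By \eqref{eq:Xi}, the integral on the right has the form $J(r)$ of Lemma \ref{lem:decay}, with $\Phi=f+\ell\cdot\mathbf b$ independent of $u$. Take $\beta'\in(s+1,\beta)$ and $\eta\geq0$ in that lemma, and sum over dyadic annuli.
\end{proof}

We next pass from the ambient space to $Y$.

\begin{lemma}\label{lem:restrict}
The function $\Psi(z,\tau)=\int_\bC|r|^{2s-2}\,\Xi(r\mathbf b)\,dr$ is integrable on $Y^*\times\bC$ with respect to $|g|^2\phi_0\,|\Omega|^2d\tau$.
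\end{lemma}

\begin{proof}
For $\varrho\geq1$ consider
\begin{align*}
\mathcal T(\varrho)&=\pi\varrho^2\int\Psi\,e^{-\varrho^2|f|^2/4}\,d\mu\\
&=\iiint|r|^{2s-2}\,e^{-|P|^2/\varrho^2}\,\Xi(r\mathbf b)\,e^{i\re(Pf)}\,d\mu\,dP\,dr.
\end{align*}
The triple integral converges absolutely by Lemma \ref{lem:volume}. Near $Y^*$ the function $f$ is a local coordinate, so by Fatou's lemma it suffices to bound $\mathcal T(\varrho)$ independently of $\varrho$.

Let $\chi$ be a smooth function on $\bC$ which equals $1$ near $0$ and has small support. We split the triple integral by means of $1=(1-\chi(r/P))+\chi(r/P)$. In the first part $|P|\leq C|r|$. Its absolute value is thus at most $C'\int|r|^{2s}W(r)\,dr$, which is finite by Lemma \ref{lem:volume}.

In the second part we substitute $r=Pu^c$, where $c$ is a positive integer with $cs\in\bZ$. By \eqref{eq:Xi} it becomes
$$
\int|P|^{2s}\,e^{-|P|^2/\varrho^2}J(P)\,dP,
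$$
where $J$ is as in Lemma \ref{lem:decay} for
$$
\Phi=f+u^c\,\ell\cdot\mathbf b,\qquad\phi=c\,|u|^{2cs-2}\chi(u^c)\,\theta(\ell)\,\phi_0(z,\tau).
$$
Note that $\phi$ is smooth. Use a radial dyadic partition of unity in $P$, and take $\beta'\in(s+1,\beta)$. By Lemma \ref{lem:decay}, the annulus $|P|\approx2^l$ contributes $O(2^{l(2s+2-2\beta')})$, uniformly in $\varrho$. The disc $|P|\leq1$ contributes $O(1)$. The sum is therefore bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
At a general point of $E$ choose a small algebraic slice to the $\bC^*$-action, with local coordinates $\zeta_1,\dots,\zeta_n$ such that $E=\{\zeta_1=0\}$. Acting on the slice by $\rho\in\bC^*$ gives a generically finite map to $Y^*$. Up to units, $\Omega$, $g$ and $G_k$ pull back to
$$
\rho^{I-1}\zeta_1^{A-1}\,d\rho\wedge d\zeta,\qquad\rho^j,\qquad\rho^{e_k}\zeta_1^{\lambda_k}.
$$
For small $\tau$ consider the region $|\rho|\leq|\tau|^B$, $|\zeta_1|\leq|\tau|^L$. Its mass for $|g|^2|\Omega|^2$ is comparable to $|\tau|^{2B(I+j)+2LA}$. On it we have $|\mathbf b|\leq C|\tau|^T$. Integrating over the $r$ for which $|r\tau^T|$ lies in a suitable fixed small interval, we get $\Psi\geq C^{-1}|\tau|^{-2sT}$ there. Lemma \ref{lem:restrict} then forces
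$$
B(I+j)+LA+1>s\,(Lt+Bd).
$$
The integer $B$ does not depend on $s$. Letting $s\to(I+j)/d$, we obtain
$$
LA+1\geq\frac{I+j}{d}\,Lt.
$$
Finally let $L\to\infty$ and $t\to t_1$.
\end{proof}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $f$ is monic in $y$, the functions $x_0,\dots,x_n$ have no common zero on $Y^*$. So $v(x_i)=0$ for some $i$. Take $g=x_i^{\lfloor(a-a_0)/a_i\rfloor}$, whose degree $j$ satisfies $j_0\leq j\leq a-a_0$. By Proposition \ref{prop:S}, every positive rational number
$$
t_1\leq\frac{d}{d-a}\,(ma_0S-A)
$$
satisfies the hypothesis of Proposition \ref{prop:A}. Hence
$$
ma_0S-A\leq\frac{d-a}{I+j_0}\,A,
$$
which also holds trivially if the left side is not positive. The theorem follows from \eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
The hypersurface avoids the only singular point of $\bP(1^{n+1},a)$, so it is quasi-smooth and well-formed. Also $n\geq2$, since $I>0$. We have $a_0=1$, $j_0=a-1$ and $I+d-a=n+1$. So Theorem \ref{thm:main} gives
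$$
\delta(X)\geq\frac{(n+1)(I+a-1)}{I(n+a)}=1+\frac{(d-a)(a-1)}{I(n+a)}>1.
$$
The K\"ahler--Einstein metric exists by \cite{CDS15,Tia15}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:triple}]
By \cite{Laz80,Fuj88}, a smooth triple cover of $\bP^n$ with $n\geq4$ embeds over $\bP^n$ in the total space of a line bundle. It therefore has the form \eqref{eq:cover} with $q=3$ and $a\geq1$. If $a\geq2$ we apply Theorem \ref{thm:cover}. If $a=1$ it is a smooth cubic. Smooth cubics are K-stable by \cite{Liu22} for $n=4$. For $n\geq5$ this is due to Kong--Shen--Zhao--Zhao, Pan--Wu and Liu--Xu, see \cite{LX26}.
\end{proof}

\section{Examples}\label{sec:ex}

We first test the bound of Theorem \ref{thm:cover} against an explicit valuation.

\begin{example}\label{ex:sharp}
Let $X\subset\bP(1^{n+1},a)$ be the smooth Fano hypersurface
$$
y^q+x_0^{d-1}x_1+x_1^d+\dots+x_n^d=0,
$$
where $a,q\geq2$. The functions $y,x_2,\dots,x_n$ are local coordinates at $[1:0:\dots:0]$. Let $E$ be the exceptional divisor of the weighted blowup with weights $(a,1,\dots,1)$. Then $A=n+a-1$ and $v(x_1)=d$. The associated graded ring of $v$ is obtained by deleting $x_1^d$ from the equation, and its bigraded Hilbert series gives $(n+1)S=n+d-1$. Together with Theorem \ref{thm:cover}, this shows that
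$$
\frac{(d-a)(a-1)}{I(n+a)}\leq\delta(X)-1\leq\frac{(d-a)(d-2)}{I(n+d-1)}.
$$
For fixed $a$ and $d$, both sides have order $n^{-2}$. For double covers they differ by a factor less than $2$.
\end{example}

The last example shows what remains when two weights exceed $1$.

\begin{example}\label{ex:two}
Let $X\subset\bP(1^n,2,3)$ be a smooth well-formed Fano hypersurface of degree $d=6k$, so that $I=n+5-d$. Here $j_0=2$, and Theorem \ref{thm:main} gives
$$
\delta(X)\geq\frac{(n+1)(I+2)}{I(n+4)}.
$$
Thus $X$ is K-stable whenever $I<\frac23(n+1)$. For larger index this estimate does not decide K-stability.
\end{example}

\end{document}
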